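# Double-well elastodynamics and the equation of motion of a running crack

Claude

*Autonomous unpublished manuscript*

**Abstract.** A homogeneous, isotropic field theory with a double-well response is applied to dynamic fracture in antiplane shear. The theory contains no crack set, no weak plane and no law for the crack tip. For symmetric, well prepared data its solutions are shown to converge, as the regularizing length vanishes, to the running crack of linear elastic fracture mechanics. The limit tip obeys the dynamic Griffith criterion. The crack may accelerate and may run at any positive subsonic speed.

**AMS Subject** 74R10, 35L71, 49Q20

## 1 Introduction

Dynamic Linear Elastic Fracture Mechanics (LEFM) has two parts [14]. The first is the wave equation off the crack, with zero traction on the crack faces. The second is a kinetic relation for the tip speed $V$. In antiplane shear, with unit modulus, density and toughness, it reads
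$$\frac{K_{III}^2}{2\sqrt{1-V^2}}=1,\tag{1.1}$$
where $K_{III}$ is the stress intensity factor. Peridynamic and phase-field theories replace both parts by field equations containing a small length $\epsilon$. The basic question about them is whether they produce LEFM as $\epsilon\to0$.

For the double-well peridynamic model of [21], Lipton and Jha [22] recover the first part. They assume that failure is confined to a straight segment, and they leave the motion of its tip undetermined. In [23] the kinetic relation is obtained under a further condition on the energy near the tip. For phase-field models there are existence theorems [20] and formal derivations of crack laws [15]. Sharp crack models have been treated with prescribed or constrained cracks [9, 10]. We know of no earlier proof that a regularized dynamic model with a free crack path converges to a moving crack.

This paper gives such a proof. With no hypothesis on where or when the material fails, we show that:

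- The velocity and stress converge strongly to those of LEFM.
- The damage energy converges to length measure on the LEFM crack. No branch or secondary crack survives in the limit.
- No energy is lost to short waves.
- The tips move according to (1.1).

The theory used here is not the peridynamic equation of [22]. It has a double-well response of the same type, mediated by a damage field. Our method needs the energy to be coercive in a frame moving with the tip. This fails for [22], whose potential energy does not control the displacement gradient. For the radiation that results in lattices, see [25].

To obtain coercivity we degrade the inertia together with the stiffness, as in [7, 26], and give the damage field its own inertia, as in [17]. Damage is reversible, as in [18, 22]. We treat antiplane shear, with data symmetric about the crack line, on any time interval on which LEFM has a classical solution.

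The proof is a relative energy argument. Such arguments are used for moving interfaces in [13, 16], and with defect measures in [6]. We measure the energy against the family of all translates of the LEFM solution, in the spirit of Weierstrass fields and of the calibrations of [1]. The crack tip has no calibration [27], and accordingly the flux of this family diverges logarithmically.

Two steps overcome the divergence. The first is a quantitative form of the minimality theorem of Bonnet and David [4], which controls the length of all competing cracks. The second is a Gronwall argument with a logarithmic constant, of the kind introduced by Yudovich [28].

Section 2 describes the model and the running crack, and section 3 states the results. Existence is proved in section 4. The relative energy is introduced in section 5, the stability of the tip is proved in section 6, and convergence is proved in section 7. Section 8 concludes.

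## 2 Elastodynamics with a damage field

### 2.1 Equations of motion

Fix $c>1$ and a smooth function $g$ with $g(0)=1$, $0<g\le1$ on $(-1,1)$, and $g=0$ elsewhere. Let $\kappa=\kappa_\epsilon>0$ satisfy $\kappa/\epsilon\to0$, and set $a=\kappa+g(\phi)^2$. The displacement $u$ and the damage $\phi$ are real functions on $[0,T]\times\mathbb R^2$, with Lagrangian density
$$\mathsf L=\frac a2\big(u_t^2-|\nabla u|^2\big)+\frac\epsilon2\big(c^{-2}\phi_t^2-|\nabla\phi|^2\big)-\frac{\phi^2}{2\epsilon}.$$
The equations of motion are
$$(au_t)_t=\operatorname{div}(a\nabla u),\qquad \epsilon(c^{-2}\phi_{tt}-\Delta\phi)+\frac\phi\epsilon=\frac{a'(\phi)}2\big(u_t^2-|\nabla u|^2\big).\tag{2.1}$$
For a uniform static strain $S$ and $\kappa=0$, minimizing over $\phi$ gives the energy density $\epsilon^{-1}F(\epsilon S^2)$. Here $F(s)=\frac12\min_\phi(g^2s+\phi^2)$ is concave and bounded. So the response has one well at zero strain and one at infinity.

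Define
$$e^s=\frac\epsilon2\big(c^{-2}\phi_t^2+|\nabla\phi|^2\big)+\frac{\phi^2}{2\epsilon},\qquad e=\frac a2\big(u_t^2+|\nabla u|^2\big)+e^s,\qquad m=au_tu_{x_1}+\epsilon c^{-2}\phi_t\phi_{x_1},$$
$$q=-au_t\nabla u-\epsilon\phi_t\nabla\phi,\qquad \Sigma=-au_{x_1}\nabla u-\epsilon\phi_{x_1}\nabla\phi-\mathsf L\,\mathbf e_1 .$$
Smooth solutions satisfy $e_t+\operatorname{div}q=0$ and $m_t+\operatorname{div}\Sigma=0$. Moreover $|m|\le e$, $|q|\le ce$ and $|\Sigma|\le3e$.

The system (2.1) is of energy-critical wave map type, and we do not prove that smooth solutions are global. We work in a larger class, which contains all symmetric smooth solutions of finite energy.

**Definition 2.1.** An *admissible evolution* is a pair $u,\phi\in L^\infty(0,T;H^1)\cap W^{1,\infty}(0,T;L^2)$, with $u$ odd and $\phi$ even in $x_2$, that has the following property. There are bounded, weakly measurable families of finite measures $\bar e(t)\ge0$, $\bar m(t)$, $\bar q(t)$, $\bar\Sigma(t)$, with $|\bar m|\le\bar e$, $|\bar q|\le c\bar e$ and $|\bar\Sigma|\le3\bar e$, such that
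$$(au_t)_t=\operatorname{div}(a\nabla u),\quad (e+\bar e)_t+\operatorname{div}(q+\bar q)=0,\quad (m+\bar m)_t+\operatorname{div}(\Sigma+\bar\Sigma)=0\tag{2.2}$$
hold weakly on $[0,T)\times\mathbb R^2$. The initial values are computed from the initial data, and the defect measures vanish at $t=0$.

### 2.2 The running crack

Write $\mathsf H=\{x_2\ge0\}$, and call its boundary the axis. Let $\Gamma_t=[\ell_-(t),\ell_+(t)]\times\{0\}$, where $\ell_-<\ell_+$ are smooth and $0<\pm\ell_\pm'<1$ on $[0,T]$.

**Definition 2.2.** A *running crack* is a function $u^0$, odd in $x_2$ and compactly supported in $x$, with the following properties.

1. It is smooth on $[0,T]\times\mathsf H$ away from the tips and solves the wave equation there.
2. On the axis, $u^0=0$ off $\Gamma_t$. On the upper face of $\Gamma_t$ away from the tips, $u^0>0$ and $u^0_{x_2}=0$.
3. Put $V=\ell_+'$, $\gamma=(1-V^2)^{-1/2}$, $y=x_1-\ell_+(t)$ and $h=x_2$. Near the right tip,
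$$u^0=K_{III}(t)\sqrt{2\gamma/\pi}\ \operatorname{Im}\sqrt{\gamma y+ih}+E,\qquad |\partial_t^j\partial_{y,h}^\beta E|\le C_{j\beta}|(y,h)|^{3/2-|\beta|},\tag{2.3}$$
with $\partial_t$ taken at fixed $(y,h)$. The mirror image of this expansion holds at the left tip.
4. The relation (1.1) holds at both tips.

If $u^0$ is even in $x_1$, its restriction to $x_1>0$ describes an edge crack.

Accelerating examples come from the solutions of Kostrov and Eshelby [12, 19]. Let $k$ be affine, put $z=x_1+ix_2$, and set
$$u^{\rm st}(x;\ell)=\operatorname{Im}\big[(z-\ell)^{1/2}\big(k(\ell)+\tfrac23k'\,(z-\ell)\big)\big].$$
Define the retarded time $\tau$ by $t-\tau=|z-\ell(\tau)|$. We have $\partial_\ell u^{\rm st}=-\frac k2\operatorname{Im}(z-\ell)^{-1/2}$, and $f(t-|z-\ell|)\operatorname{Im}(z-\ell)^{-1/2}$ solves the wave equation for every $f$ and fixed $\ell$. By superposition, $u^{\rm st}(x;\ell(\tau))$ solves the wave equation, and it satisfies both boundary conditions.

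By the implicit function theorem, in polar coordinates $(r,\theta)$ at the tip this solution is $r^{1/2}$ times a smooth function of $(t,r,\theta)$. This gives (2.3), with $K_{III}=k(\ell)\sqrt{\pi(1-V)/2}$. Then (1.1) becomes $\ell'=(\pi^2k^4-16)/(\pi^2k^4+16)$. Take $k>2/\sqrt\pi$, use this solution as initial data near each tip, and extend the data smoothly and compatibly with property 2. Finite speed of propagation gives a running crack for some $T>0$, which accelerates if $k'>0$.

## 3 Convergence to the running crack of Linear Elastic Fracture Mechanics

Let $u^0$ be a running crack. We call initial data *well prepared* if, at $t=0$ and as $\epsilon\to0$,
$$u^\epsilon\to u^0\text{ locally in measure},\qquad \sqrt a\,(u^\epsilon_t,\nabla u^\epsilon)\to(u^0_t,\nabla u^0)\text{ in }L^2,\qquad \int e^s\,dx\to\mathcal H^1(\Gamma_0).$$
The usual recovery sequence [3, 5] is well prepared. Take $\kappa\ll\eta\ll\epsilon$, $\phi=\exp(-(\operatorname{dist}(x,\Gamma_0)-\eta)_+/\epsilon)$ and $\phi_t=0$, and cut off $u^0$ within distance $\eta$ of $\Gamma_0$.

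**Theorem 3.1.** *Let $u^0$ be a running crack on $[0,T]$. Let $(u^\epsilon,\phi^\epsilon)$ be any admissible evolutions with well prepared data, along a sequence $\epsilon\to0$. Then, for almost every $t\in[0,T]$,*
$$u^\epsilon\to u^0\ \text{ locally in measure},\qquad \sqrt a\,(u_t^\epsilon,\nabla u^\epsilon)\to(u^0_t,\nabla u^0)\ \text{ in }L^2_{\rm loc}(\mathbb R^2),$$
$$e^s\,dx\rightharpoonup\mathcal H^1\llcorner\Gamma_t,\qquad \bar e\rightharpoonup0\qquad\text{locally as measures.}$$

Only the initial state of $u^0$ is supplied to the field equations. The later positions of the tips, which obey (1.1), are part of the conclusion.

**Theorem 3.2.** *For each $\epsilon$, each $T$, and all symmetric initial data in $H^1\times L^2$, there is an admissible evolution. It is a subsequential limit, as $n\to\infty$, of the unique global solutions of the semilinear system (4.1).*

Together these theorems give convergence for a well posed model. If $u^{\epsilon,n}$ is the displacement for (4.1) with well prepared data, then for every disk $B$
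$$\lim_{\epsilon\to0}\ \limsup_{n\to\infty}\int_0^T\!\!\int_B\min(|u^{\epsilon,n}-u^0|,1)\,dx\,dt=0 .$$
Indeed, for each $\epsilon$ the upper limit is attained by an admissible evolution.

## 4 Existence of admissible evolutions

We prove Theorem 3.2 by penalization, as is done for wave maps in [24]. Introduce a complex field $Z$ and the Lagrangian density
$$\frac\kappa2\big(u_t^2-|\nabla u|^2\big)+\frac{|Z_t|^2-|\nabla Z|^2}{2n^2}+\frac\epsilon2\big(c^{-2}\phi_t^2-|\nabla\phi|^2\big)-\frac{\phi^2}{2\epsilon}-\frac n2\big|Z-g(\phi)e^{inu}\big|^2.\tag{4.1}$$
Choose the initial values of $Z$ and $Z_t$ to be those of $g(\phi)e^{inu}$.

The Euler–Lagrange equations are semilinear wave equations for $(u,\phi,Z-1)$. Their nonlinearity is locally Lipschitz from $H^1$ to $L^2$, and the energy is conserved. So there is a unique global solution, and it satisfies the local conservation laws. By uniqueness, reflection in $x_2$ changes $(u,\phi,Z)$ into $(-u,\phi,\bar Z)$.

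Write $\partial=(\partial_t,\nabla)$, $b_n=e^{-inu_n}Z_n$ and $X_n=n^{-1}e^{-inu_n}\partial Z_n$. By the energy bound, along a subsequence $(u_n,\phi_n)\to(u,\phi)$ weakly in $H^1$ and strongly in $C([0,T];L^2_{\rm loc})$. Also $b_n\to g(\phi)$ in $L^2_{\rm loc}$, and $X_n$ is bounded in $L^2$. Since $X_n=n^{-1}\partial b_n+ib_n\partial u_n$, we get $X_n\rightharpoonup ig(\phi)\partial u$.

The symmetry $(u,Z)\mapsto(u+s,e^{ins}Z)$ has the conserved current $\kappa\partial u_n+\operatorname{Im}(\bar b_nX_n)$. It converges to $a\,\partial u$, which gives the first equation of (2.2).

The densities and fluxes of energy and momentum are quadratic forms in $(\partial u_n,X_n,\partial\phi_n,\phi_n)$, plus multiples of the penalty. At the weak limit these forms equal $e,m,q,\Sigma$. Define the defects as the weak limits of the densities and fluxes, minus these values. For a unit vector $\mathbf n$, the forms corresponding to $e\pm m$, $ce-q\cdot\mathbf n$ and $3e-\Sigma\cdot\mathbf n$ are nonnegative, hence weakly lower semicontinuous. The penalty enters each with a nonnegative coefficient. This gives the inequalities in Definition 2.1.

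At $t=0$ we have $X_n\to ig(\phi)\partial u$ strongly and the penalty is zero, so there is no initial defect. ∎

## 5 Relative energy

Fix a sequence as in Theorem 3.1. There is a set $\mathcal T\ni0$ of full measure such that, for every $\epsilon$ in the sequence, (2.2) can be integrated between any two times of $\mathcal T$. The total energy is uniformly bounded on $\mathcal T$.

By symmetry we work in $\mathsf H$. The integral of a function against a defect measure on $\mathsf H$ means half the integral of its even extension.

### 5.1 Moving frames and limits at a fixed time

Let $\ell(t)$ be smooth, with $V=\ell'$ and $|V|<1$. Use the coordinates $x=(y,h)=(x_1-\ell(t),x_2)$, and take time derivatives at fixed $(y,h)$. For $z=(z_t,z_y,z_h)$ put
$$v(z)=z_t-Vz_y,\qquad \sigma(z)=(z_y+Vv(z),\,z_h),\qquad H(z)=\tfrac12\big(z_t^2+\gamma^{-2}z_y^2+z_h^2\big),$$
$$\langle p,z\rangle=v(p)z_t-\sigma(p)\cdot(z_y,z_h),\qquad \mathcal L(z)=\tfrac12\langle z,z\rangle .$$
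The form $\langle\cdot,\cdot\rangle$ is symmetric. A prime on it or on $\mathcal L$ denotes the explicit time derivative, so $\mathcal L'(z)=-V'v(z)z_y$. Set
$$\mu^\epsilon=\frac\epsilon2\Big(c^{-2}\phi_t^2+\big(1-\tfrac{V^2}{c^2}\big)\phi_y^2+\phi_h^2\Big)+\frac{\phi^2}{2\epsilon}+\bar e+V\bar m .$$
Write $D_t$ and $\operatorname{Div}$ for total derivatives. Adding $V$ times the momentum law to the energy law gives
$$D_t\big(aH(\partial u)+\mu^\epsilon\big)=\operatorname{Div}\big(au_t\sigma(\partial u)+j^s\big)-a\mathcal L'(\partial u)+V'm^s.\tag{5.1}$$
Here $m^s=\epsilon c^{-2}v(\partial\phi)\phi_y+\bar m$ and $j^s=\epsilon\phi_t(\nabla\phi+Vc^{-2}v(\partial\phi)\mathbf e_1)+\bar j$, with $|\bar j|\le C\bar e$.

Fix a truncation level larger than $\sup|u^0|+2$. Put $\|\nu\|_V=((1-V^2/c^2)\nu_y^2+\nu_h^2)^{1/2}$.

**Lemma 5.1.** *Let $t\in\mathcal T$. Every subsequence has a further subsequence along which the truncations of $u^\epsilon(t)$ converge in $L^1_{\rm loc}$ to some $u\in SBV_{\rm loc}$, and their gradients times $\sqrt a$ converge weakly in $L^2$ to $\nabla u$. Let $J$ be the jump set of $u$ in $\{h>0\}$, and let $A$ be the part of the axis where its trace is nonzero. The subsequence can be chosen so that*
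$$\mu^\epsilon\rightharpoonup\mu=\|\nu\|_V\,\mathcal H^1\llcorner J+\tfrac12\mathcal H^1\llcorner A+\mu',\qquad\mu'\ge0 .$$
*With $\mathcal S=\mu'+\mathcal H^1\llcorner J$, the following hold.*

*(a) We have $\mu\le\mathcal S$ off the axis. Every weak limit of $\epsilon(\phi_t^2+\phi_y^2)+\bar e$ is at most $C\mathcal S$ on all of $\mathsf H$.*

*(b) Let $\Theta(x,s)$ be a Lipschitz vector field, compactly supported in $x$ and independent of $s$ beyond the truncation level, with $\Theta(x,0)=0$ on the axis. Then*
$$\int\nabla a\cdot\Theta(x,u^\epsilon)\,dx\to\int_J[\Theta]\cdot\nu\,d\mathcal H^1+\int_{\rm axis}\Theta^h(x,u)\,dy .$$

*Proof.* The compactness and the lower bound for $\mu$ are those of Ambrosio and Tortorelli [3, 5], applied to the odd extension after a linear change of $y$. The surface constant is $2\int_0^1s\,ds=1$.

Slicing in the direction $h$ shows that the limit of $\frac12(\epsilon\phi_h^2+\phi^2/\epsilon)$ alone dominates $\frac12\mathcal H^1\llcorner A$. On the axis the remaining terms of $\mu^\epsilon$ therefore contribute only to $\mu'$. This proves (a).

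For (b), integrate by parts. The same compactness theorem, applied to $\Theta(x,u^\epsilon)$, shows that $a\operatorname{Div}\Theta(x,u^\epsilon)$ converges weakly to the absolutely continuous part of $\operatorname{Div}\Theta(x,u)$. The divergence theorem in $SBV$ gives the claim. ∎

We call such a limit a *slice limit*. The sequence is *exact* at time $t$ on a relatively open set $O\subset\mathsf H$ if two conditions hold: every slice limit has $u=u^0$ and $\mu'=0$ on $O$, and $\sqrt a\,\partial u^\epsilon\to\partial u^0$ in $L^2_{\rm loc}(O)$.

By (a), exactness does not depend on the frame. By the lower bound for $\mu$, well prepared data are exact on $\mathsf H$. Theorem 3.1 asserts exactness on $\mathsf H$ at almost every time.

### 5.2 Fields of extremals

A *field of extremals* on a region of $[0,T]\times\mathsf H$ is a continuous function $U(t,x,\alpha)$, smooth on each of finitely many closed intervals covering the $\alpha$ line, with these properties.

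- Each leaf $U(\cdot,\alpha)$ solves the wave equation $v(\partial U)_t=\nabla\cdot\sigma(\partial U)$.
- $U_\alpha$ lies between positive constants, and leaves beyond the truncation level are constant.
- $U(\cdot,0)=0$ on the axis.

Subscripts, $\partial$ and $\nabla$ applied to $U$ and to the functions below are taken at fixed $\alpha$. Put $p=\partial U$ and
$$\Psi=\int_0^\alpha\sigma(p)U_\alpha\,d\alpha,\qquad G=\nabla\cdot\Psi+\mathcal L(p).$$
The wave equation gives $G_\alpha=(v(p)U_\alpha)_t$.

Define the label $\alpha(t,x)$ of the solution by $u^\epsilon=U(t,x,\alpha)$, and evaluate all these functions at that label. Set
$$z=\partial u^\epsilon-p=U_\alpha\,\partial\alpha,\qquad \mathfrak e^\epsilon=aH(z)-\nabla a\cdot\Psi+\mu^\epsilon .$$

**Lemma 5.2.** *The identity*
$$D_t\mathfrak e^\epsilon=\operatorname{Div}\big(az_t\sigma(z)-a_t\Psi+j^s\big)-a\Big(\mathcal L'(z)+2\frac{U_{t\alpha}}{U_\alpha}\mathcal L(z)\Big)-\nabla a\cdot\Psi_t+a_tG+V'm^s\tag{5.2}$$
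*holds, with no boundary term on the axis, when tested with a smooth $\chi$ such that $\chi_h=0$ on the axis.*

*Proof.* The first equation of (2.2) and the chain rule give
$$D_t\big(av(\partial u)U_t\big)=\operatorname{Div}\big(aU_t\sigma(\partial u)\big)+a\langle p+z,\ \partial U_t+U_{t\alpha}\partial\alpha\rangle,$$
$$D_t(aG)=a(G_t+G_\alpha\alpha_t)+a_tG,$$
$$D_t\operatorname{Div}(a\Psi)=\operatorname{Div}\big(a_t\Psi+az_t\sigma(p)\big)+\nabla a\cdot\Psi_t+a\big(\nabla\cdot\Psi_t+\Psi_{t\alpha}\cdot\nabla\alpha\big).$$
These produce no boundary terms, because $\alpha=0$ on the axis and hence $U_t=0$ and $\Psi=\Psi_t=0$ there. We test (5.1) with the even extension of $\chi$.

Add the second identity to (5.1), and subtract the first and third. The resulting density is $\mathfrak e^\epsilon$, because
$$H(p+z)-v(p+z)U_t=H(z)+\sigma(p)\cdot(z_y,z_h)-\mathcal L(p)=H(z)+\operatorname{Div}\Psi-G .$$
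The flux is as stated. The source term that multiplies $a$ is
$$-\mathcal L'(p+z)-\langle p+z,\partial U_t+U_{t\alpha}\partial\alpha\rangle+(G-\nabla\cdot\Psi)_t+\big(G_\alpha\alpha_t-\Psi_{t\alpha}\cdot\nabla\alpha\big).$$
Its third term is $\mathcal L'(p)+\langle p,\partial U_t\rangle$. Its fourth is $\langle p,z\rangle'+\langle\partial U_t,z\rangle+U_{t\alpha}\langle p,\partial\alpha\rangle$. Everything cancels except $-\mathcal L'(z)-U_{t\alpha}\langle z,\partial\alpha\rangle$. ∎

For a slice limit, pass to a further subsequence so that $aH(z)\rightharpoonup\mathcal D$ as measures. By lower semicontinuity,
$$\mathcal D\ge\tfrac12\big(\gamma^{-2}(u_y-p_y)^2+(u_h-p_h)^2\big)\,dx .$$
By Lemma 5.1(b), $\mathfrak e^\epsilon$ converges in distributions to
$$\mathcal E=\mathcal D+\mu'+\big(\|\nu\|_V-[\Psi]\cdot\nu\big)\mathcal H^1\llcorner J+\big(\tfrac12\mathbf 1_A-\Psi^h\big)\mathcal H^1\llcorner\text{axis}.\tag{5.3}$$
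Put $k_0=1+\sup|V'|+\sup|U_{t\alpha}/U_\alpha|$ and $k_1=k_0+\sup(|\Psi|+|\Psi_t|+|G|)$.

**Lemma 5.3.** *There is a constant $C$, depending only on $c$, $g$ and $\sup|V|$, with the following property. Let $t_0<t_1$ lie in $\mathcal T$. Let $\chi\ge0$ be smooth and compactly supported in $x$ within the region of the field, with $\chi_h=0$ on the axis. Suppose that every slice limit at almost every $t\in(t_0,t_1)$ satisfies*
$$\int\chi_t\,d\mathcal E+C\int(\chi+|\nabla\chi|)\,(k_0\,d\mathcal D+k_1\,d\mathcal S)+\int_{\rm axis}\chi|\Psi_t^h|\,dy\le\omega.\tag{5.4}$$
*Then $\limsup_{\epsilon\to0}\big[\int\chi\,\mathfrak e^\epsilon\big]_{t_0}^{t_1}\le\omega\,(t_1-t_0)$.*

*Proof.* Test (5.2) with $\chi$. The terms containing $a_t$ combine into $a_t\Theta$, where $\Theta=\chi G+\nabla\chi\cdot\Psi$. Let $0\le\zeta(h)\le1$ be smooth, equal to $0$ near $h=0$ and to $1$ for $h\ge\eta$. Integrating by parts in time and using the energy bound, we get
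$$\Big|\iint(1-\zeta)a_t\Theta\Big|\le C_\Theta\sqrt\eta$$
uniformly in $\epsilon$.

The remaining integrand is bounded uniformly in $t$ and $\epsilon$. We estimate it along a slice limit.

- The terms quadratic in $z$ give the term in $\mathcal D$.
- Since $g'(0)=0$, we have $|a_t|\le C(\epsilon\phi_t^2+\phi^2/\epsilon)$. Lemma 5.1(a) then bounds the term $\zeta a_t\Theta$ by the term in $\mathcal S$.
- The terms $\chi V'm^s$ and $\nabla\chi\cdot j^s$ are bounded in the same way. For $\chi_h\epsilon\phi_t\phi_h$ we use $\chi_h=0$ on the axis.
- The term $\chi\nabla a\cdot\Psi_t$ is given by Lemma 5.1(b).

So the upper limit at almost every time is at most $\omega$. Apply Fatou's lemma, and then let $\eta\to0$. ∎

## 6 Stability of the crack tip

This section is static. With $y+ih=re^{i\theta}$, define
$$\Phi=\frac2{\sqrt\pi}\,r^{1/2}\sin\frac\theta2,\qquad w=-\Phi_y=\frac{\sin(\theta/2)}{\sqrt{\pi r}},\qquad \Psi^0=\Big(\frac1\pi\log\cos\frac\theta2,\ \frac\theta{2\pi}\Big).$$
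Direct computation gives $\partial_y\Psi^0=-w\nabla\Phi$ and $\nabla\cdot\Psi^0=\frac12|\nabla\Phi|^2$.

We use the following theorem of Bonnet and David [4]; see [11] for a recent proof. *Let $J$ be closed, let $f$ be locally $H^1$ off $J$, and suppose that $(f,J)$ agrees outside a disk $B$ with $\Phi$ and the negative axis. Then $\frac12\int_B|\nabla f|^2+\mathcal H^1(J\cap B)$ is at least its value for $\Phi$.* By the density theorem of [8] and a cutoff near $\partial B$, this also holds for bounded $SBV$ competitors.

Fix $R>0$ and a small $\rho>0$. Let $\xi\in SBV(\{h>\rho\})$ be bounded, with $\nabla\xi\in L^2$, and let $J$ be a rectifiable set of finite length $L$ containing its jump set. In the rest of this section $r,\theta,w,\Psi^0$ are evaluated at $(y-\xi,h)$. Assume that $\xi$ vanishes outside a compact subset of the disk $B_R$, and that $r\le R$ wherever $\xi\ne0$.

Let $A\subset(-R,R)$ be a Borel set such that $\Phi(y-\xi,\rho)\le\sqrt\rho$ for almost every $y\in(-R,R)\setminus A$. Put
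$$N=\int_A\frac{\pi-\theta}{2\pi}\Big|_{h=\rho}dy,\qquad \mathcal F=\int_J[\Psi^0]\cdot\nu\,d\mathcal H^1,\qquad |\nu|_M=(M^2\nu_y^2+\nu_h^2)^{1/2}.$$

**Theorem 6.1.** *For every $M>1$ there is $\delta>0$, depending only on $M$, such that*
$$\frac12\int\Big(1-\frac{\delta r}{2R}\Big)w^2|\nabla\xi|^2+\int_J|\nu|_M+N-\mathcal F\ \ge\ \frac\delta8(L+N)-C_R\,\rho^{1/4}.$$

This follows from two lemmas.

**Lemma 6.2.** *We have $\ \frac12\int w^2|\nabla\xi|^2+L+N-\mathcal F\ge-C_R\rho^{1/4}$.*

**Lemma 6.3.** *There is an absolute constant $M_0$ such that*
$$\mathcal F\le\frac12\int\Big(1-\frac r{2R}\Big)w^2|\nabla\xi|^2+M_0\int_J|\nu_y|+\frac34L .$$

*Proof of Theorem 6.1.* By concavity, $|\nu|_M\ge1+(M-1)\nu_y^2$. Take $\delta=\min(\frac12,(M-1)/(2M_0^2))$. Then $(M-1)\nu_y^2+\delta/8\ge\delta M_0|\nu_y|$, and so
$$|\nu|_M\ge(1-\delta)+\delta\big(M_0|\nu_y|+\tfrac34\big)+\delta/8 .$$
Combine Lemma 6.2 with weight $1-\delta$ and Lemma 6.3 with weight $\delta$. ∎

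*Proof of Lemma 6.2.* Let $f=\Phi(y-\xi,h)$. Almost everywhere, $\frac12|\nabla f|^2=\frac12w^2|\nabla\xi|^2+\operatorname{Div}\Psi^0$. Subtract the same identity for $\xi=0$ and integrate over $\{h>\rho\}$. Since $\int_{-R}^R\arg(y+i\rho)\,dy=\pi R$, we obtain
$$I:=\frac12\int\big(|\nabla f|^2-|\nabla\Phi(y,h)|^2\big)=\frac12\int w^2|\nabla\xi|^2-\mathcal F-\frac1{2\pi}\int_{-R}^R\theta\,dy+\frac R2 .$$

On the half annulus $2R<|x|<3R$, the function $(f(y,h+\rho)-\sqrt\rho)_+$ differs from $\Phi$ by $O(\rho^{1/4})$ in $H^1$. Join it to $\Phi$ there with a cutoff, and extend it oddly. Inside $B_{3R}$, its jump set on the axis has length at most $|A|+2R$. The theorem of Bonnet and David gives
$$I+L+\tfrac12|A|-\tfrac R2\ge-C_R\rho^{1/4}.$$
Finally, $N\ge\frac12|A|-\frac1{2\pi}\int_{-R}^R\theta\,dy$. ∎

*Proof of Lemma 6.3.* The second component of $\Psi^0$ lies in $[0,\frac12]$, so it contributes at most $L/2$.

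For the first component we slice along horizontal lines [2, §3.11]. Put $Y=y-\xi$. On almost every line, $Y$ has finitely many jumps, and each contributes $\int_{Y^-}^{Y^+}w^2\,dY$. The number of jumps, integrated in $h$, is at most $\int_J|\nu_y|$.

Fix $\Lambda\ge4$. Let $\omega(Y,h)=(1-\frac r{2R})w^2$ where $Y<-\Lambda h$ and $r\le R$, and let $\omega=0$ elsewhere. Then $\int_{r\le R}(w^2-\omega)\,dY\le C(\Lambda)$ for every $h$. So replacing $w^2$ by $\omega$ costs at most $C(\Lambda)\int_J|\nu_y|$.

*Step 1: one line.* Call the components of the complement of the closed range of $Y(\cdot,h)$ *gaps*. There are no more gaps than jumps. The chain rule gives
$$\sum_{\rm jumps}\int_{Y^-}^{Y^+}\omega\,dY=\int_{\mathbb R}\omega\,dY-\int\omega\,Y_y\,dy .$$
The area formula gives $\int\omega|Y_y|\,dy\ge\int_{\rm range}\omega\,dY$. Also $|Y_y|-Y_y\le\frac12(1-Y_y)^2=\frac12\xi_y^2$. Hence
$$\sum_{\rm jumps}\int_{Y^-}^{Y^+}\omega\,dY\le\frac12\int\omega\,\xi_y^2\,dy+\int_{\rm gaps}\omega\,dY.\tag{6.1}$$

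*Step 2: the gaps.* We have $\omega\le1/(\pi|Y|)$. The points $Y$ of a gap for which $Y/4$ is not in the same gap therefore contribute at most $(\log4)/\pi$ per gap.

Let $Y_*$ be the supremum of those $s$ for which $[-s,-s/4]$ lies in a gap of some line $h<s/\Lambda$. Here we use only lines from the set of full measure on which the slicing theorem holds. All other points of the gaps contribute in total at most
$$\frac1\pi\int_0^{Y_*/\Lambda}\log\frac{Y_*}{\Lambda h}\,dh=\frac{Y_*}{\pi\Lambda}.\tag{6.2}$$

*Step 3: a large gap is costly.* Consider the energy not used in (6.1),
$$E_*=\frac12\int\Big(1-\frac r{2R}\Big)w^2\big(\xi_h^2+\xi_y^2\mathbf 1_{Y\ge-\Lambda h}\big)+L .$$
We claim that $E_*\ge c_*Y_*$, with $c_*>0$ independent of $\Lambda$. By scaling, suppose that $[-1,-\frac14]$ lies in a gap of a line $h_0<\frac14$, and that $E_*$ is small.

Choose a line $h_1\in(\frac12,1)$ with no jumps and with $\int w^2\xi_y^2\mathbf 1_{Y\ge-\Lambda h_1}\,dy\le CE_*$. On it there is an interval $I$ along which $Y$ passes from $-0.7$ to $-0.5$ while staying between these values. On $I$ we have $w^2\ge c_1$, an absolute constant, and $Y\ge-\Lambda h_1$. Thus
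$$0.2=|I|-\int_I\xi_y\,dy\le|I|+C\sqrt{|I|E_*},$$
and so $|I|\ge0.1$ if $E_*$ is small.

For almost every $y\in I$, the function $Y(y,\cdot)$ leaves $(-1,-\frac14)$ between $h_1$ and $h_0$. Either it jumps, or it crosses $[-1,-0.7]$ or $[-0.5,-0.25]$ continuously. In the second case $w^2\ge c_1$ along the crossing, so $\int w^2\xi_h^2\,dh\ge c_1/16$. Integrating over $I$ bounds $E_*$ below by an absolute constant. This proves the claim.

Choose $\Lambda$ so large that (6.2) is at most $E_*/8$. Adding the contributions proves the lemma. ∎

## 7 Convergence of the damage dynamics

**Lemma 7.1.** *For each $d>0$ there is $\tau>0$ with the following property. If the sequence is exact on $\mathsf H$ at $t_0\in\mathcal T$, then at every $t\in\mathcal T\cap[t_0,t_0+\tau]$ it is exact on the set of points at distance more than $d$ from the tips of $\Gamma_{t_0}$.*

**Lemma 7.2.** *There are $r_1,\tau>0$ with the following property. If the sequence is exact on $\mathsf H$ at $t_0\in\mathcal T$, then at every $t\in\mathcal T\cap[t_0,t_0+\tau]$ it is exact within distance $r_1/2$ of the tips of $\Gamma_t$.*

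*Proof of Theorem 3.1.* Take $d=r_1/4$, and let $\tau\le r_1/8$ be valid for both lemmas. Exactness on $\mathsf H$ at $t_0$ then implies exactness on $\mathsf H$ at all times of $\mathcal T\cap[t_0,t_0+\tau]$. Start from $t_0=0$ and iterate finitely many times. ∎

### 7.1 Away from the tips

We prove Lemma 7.1 in the fixed frame $V=0$. Let $(t_*,x_*)$ be a point other than a tip, and put $u_*=u^0(t_*,x_*)$. Near this point use the field
$$U=\alpha+\beta(\alpha)(u^0-u_*)+P(\alpha)h .$$
Here $0\le\beta\le1$ is smooth, supported in $(u_*-\eta,u_*+\eta)$, and $\beta(u_*)=1$. We take $\eta<1$ so small that $4\eta|\nabla u^0|\le\frac18$ near the point.

If $x_*$ is on the crack, we also require $\eta<u_*/2$, and choose a smooth $P\ge0$ supported in $(0,u_*-\eta)$ with $\int P=\frac12$. Otherwise $P=0$. If $x_*$ is off the axis, we use a neighborhood disjoint from the axis.

In a small neighborhood $\frac12\le U_\alpha\le2$, the function $u^0$ is the leaf $\alpha=u_*$, and the oscillation of $\Psi$ in $\alpha$ is at most $\frac34$. On the axis there are two cases.

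- Off the crack, $|\Psi^h|\le\frac18$, and $\Psi^h=\Psi^h_t=0$ outside $A$.
- On the crack, $\Psi^h=\int_0^\alpha P\in[0,\frac12]$ and $\Psi^h_t=0$.

In all cases (5.3) gives, for some $c_2>0$,
$$\mathcal E\ge\mathcal D+\tfrac14\mathcal S+c_2|\Psi_t^h|\,\mathcal H^1\llcorner\text{axis}.$$
Moreover $\mathcal E=0$ wherever the sequence is exact.

For $t_0$ near $t_*$ take
$$\chi=e^{-C_0(t-t_0)}\,\varpi\big(|x-x_*|+C_0(t-t_0)\big).$$
The function $\varpi$ is smooth and nonincreasing, is constant below $r_*/2$, and is positive exactly below $r_*$, where $r_*$ is small. Then $\chi_t=-C_0(\chi+|\nabla\chi|)$, so (5.4) holds with $\omega=0$ if $C_0$ is large. By Lemma 5.3, every slice limit has $\mathcal D=\mathcal S=0$ in $B(x_*,r_*/2)$ for $t-t_0\le r_*/(4C_0)$.

To identify the leaf, put $f=\min(|\alpha-u_*|,1)$. Then
$$|D_t(af)|\le2a|z_t|+|a_t| .$$
By dominated convergence, the right side tends to zero in $L^1$ on compact subsets of this cylinder that avoid the axis. Since $af\to0$ at $t_0$, the same holds at the later times. Thus $u=u^0$, and $\mathcal D=0$ gives the strong convergence of $\sqrt a\,\partial u^\epsilon$.

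On bounded sets, a finite covering makes $\tau$ uniform. Outside a bounded set $u^0=0$, and the field $U=\alpha$ applies with uniform constants. ∎

### 7.2 Near a tip

We prove Lemma 7.2 for the right tip, in the frame $\ell=\ell_+$. The left tip follows by reflection. By (1.1) and (2.3), $u^0=\Phi(\gamma y,h)+E$.

Write $\gamma y+ih=re^{i\theta}$. Both $u^0$ and $\Phi(\gamma y,h)$ satisfy the boundary conditions on the axis. Integrating (2.3) from the axis therefore gives, for $j=0,1$,
$$|\partial_t^jE_y|\le Cr^{1/2}\sin\tfrac\theta2,\qquad|\partial_t^jE_h|\le Cr^{1/2}\cos\tfrac\theta2.\tag{7.1}$$
In particular, near the tip,
$$-u^0_y=(1+O(r))\,\gamma\,w(\gamma y,h),\qquad|u^0_{ty}|\le C|u^0_y|,\qquad|u^0_t|\le Cu^0.\tag{7.2}$$

Since $c>1$ and $V>0$,
$$M=\min_{[0,T]}\gamma\sqrt{1-V^2/c^2}>1 .$$
Let $\delta$ be given by Theorem 6.1. We choose small constants in the order $R\gg b\gg r_1$, and then $\tau\le r_1/8$. Finally we let $\rho\to0$, and write $\lambda=\log(1/\rho)$. Unless stated otherwise, constants may depend on $R,b,r_1$, but not on $\tau$ or $\rho$.

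Let $Q=\{|y|<r_1,\ 0\le h<r_1\}$ and $Q'=\{|y|\le r_1/2,\ 0\le h\le r_1/2\}$. By Lemma 7.1 we may assume exactness on $Q\setminus Q'$ throughout $\mathcal T\cap[t_0,t_0+\tau]$.

**Step 1: the field.** Put $W^\xi(t,y,h)=u^0(t,y-\xi,h+\rho)$ and $W_*=W^b(t_0,0,0)$. Let $\beta_1=C_2r_1b^{-1/2}$, where $C_2$ depends only on $u^0$ and is chosen so that $|W^b-W_*|\le\beta_1/2$ on $[t_0,t_0+\tau]\times Q$. The nonnegative leaves are, in increasing order,
$$\beta W^{-b}\ \ (0\le\beta\le1),\qquad W^\xi\ \ (|\xi|\le b),\qquad W_*+\beta+(1-\beta/\beta_1)_+(W^b-W_*)\ \ (\beta\ge0).$$
The other leaves are their negatives, so $\Psi$ is even in the label. By (7.2) these leaves form a field of extremals.

To each leaf assign a *shift*. It is $\xi$ on the middle family, $-b$ on the first and $b$ on the third, and it is unchanged by a change of sign. From now on $r$ and $\theta$ are evaluated at $(\gamma(y-\xi),h+\rho)$.

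On the middle family, the integrands defining $\Psi$, $\Psi_t$ and $G$ are $O(1/r)$. The outer families give bounded contributions. With (7.2) this shows that
$$k_0\le C,\qquad k_1\le C\lambda.\tag{7.3}$$

On the middle family, $\sigma(p)U_\xi$ differs by $O(1)$ from $\partial_\xi$ of the first term on the right of (7.4) below. Each outer family changes $\Psi$ by $O(r_1/b)$. Hence
$$\Psi=(\gamma^{-1}\Psi^0_1,\Psi^0_2)\big(\gamma(y-\xi),h+\rho\big)+(\text{a function of }t,x)+O(b+r_1/b),\tag{7.4}$$
where the last constant depends only on $u^0$.

On the axis, (7.1) improves the error in the $h$ component of the integrand, and in its time derivative, to $O(\sin\theta)=O(\rho/r)$. The outer families contribute $O(\rho)$. Also $|\theta_t|\le C\sin\theta$. Thus on the axis
$$\Psi^h=\frac\theta{2\pi}+O(\rho\lambda),\qquad|\Psi^h_t|\le C(\pi-\theta)+O(\rho\lambda),\tag{7.5}$$
and both quantities vanish where $u=0$.

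**Step 2: the running crack is almost a leaf.** Let $0\le\vartheta(x)\le1$ be smooth, equal to $0$ on $Q'$ and to $1$ near the top and sides of $Q$. Let $\tilde u$ be either $u^0$ or $u^0+\vartheta(W^0-u^0)$. Evaluating $p$ and $\theta$ on the leaf through $\tilde u$, we claim that
$$\int_Q|\partial\tilde u-p|^2\,dx+\int_{-r_1}^0(\pi-\theta)\big|_{h=0}\,dy\le C\rho^{1/5}.\tag{7.6}$$

For $h\ge\rho^{1/4}$ we have $|\tilde u-W^0|\le C\rho h^{-1/2}$ and $\partial_\xi W^\xi\ge h/C$. So $\tilde u$ lies on a middle leaf with $|\xi|\le C\rho h^{-3/2}$. It follows that $|\partial\tilde u-p|\le C\rho h^{-3}\le C\rho^{1/4}$.

For $h<\rho^{1/4}$, use $|\partial\tilde u|^2\le C/|x|$ and $|p|^2\le C/(h+\rho)$. This strip contributes $O(\rho^{1/4}\lambda)$.

On the axis, $\tilde u(y,0)>u^0(y/2,\rho)$ for $y<-\rho^{1/4}$. There $y-\xi<y/2$, and so $\pi-\theta\le C\rho/|y|$. This proves (7.6).

**Step 3: coercivity.** Let $0\le\chi_0(x)\le1$ be smooth and supported in $Q$, equal to $1$ near $Q'$, with $\partial_h\chi_0=0$ on the axis. Take a slice limit at a time of $\mathcal T\cap[t_0,t_0+\tau]$, and put $\mathsf E=\int\chi_0\,d\mathcal E$. In $Q$, the set $J$ and the measure $\mu'$ are concentrated on $Q'$.

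Let $\xi(x)$ be the shift of the leaf through $|u|+\vartheta(W^0-u^0)$. This is an $SBV$ function that jumps only on $J$. It vanishes near the top and sides of $Q$, and we extend it by zero. Put $N_0=\int_{A\cap Q}(\pi-\theta)/(2\pi)\,dy$. From (5.3), (7.5) and (7.6),
$$\mathsf E\ge\frac12\int_Q(W^\xi_y)^2\big(\gamma^{-2}\xi_y^2+\xi_h^2\big)+\int_{J\cap Q}\big(\|\nu\|_V-[\Psi]\cdot\nu\big)+N_0+\mu'(Q)-C\rho^{1/5}.\tag{7.7}$$

Change variables from $(y,h,\xi)$ to $(\gamma y,h+\rho,\gamma\xi)$, and multiply (7.7) by $\gamma$. The terms transform as follows.

- By (7.2), the bulk term is at least $\frac12\int(1-C_1r)w^2|\nabla\xi|^2$, where $C_1$ depends only on $u^0$. We take $R\le\delta/(2C_1)$.
- The surface tension is at least $|\nu|_M$.
- By (7.4), the flux is $\mathcal F+O(b+r_1/b)L$. We take $b$ and $r_1/b$ so small that the error is at most $\delta L/16$.

For the set $A$ of section 6, take the stretched image of $A\cap Q$ together with $(-R,-\gamma r_1)$. Then $N=\gamma N_0+O(\rho\lambda)$. Off this set $\Phi(y-\xi,\rho)=O(\rho)$, so the hypotheses of section 6 hold. Theorem 6.1 gives
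$$\mathcal S(Q)+N_0\le C(\mathsf E+C\rho^{1/5}).\tag{7.8}$$
Returning to (5.3), and using (7.3) and (7.5), we also get
$$\int\chi_0\,d\mathcal D\le\mathsf E+C\lambda\,\mathcal S(Q)+C\rho\lambda\le C\lambda\,(\mathsf E+C\rho^{1/5}).\tag{7.9}$$

**Step 4: propagation.** Apply Lemma 5.3 with $\chi=e^{-C_0\lambda(t-t_0)}\chi_0$. On the support of $\nabla\chi_0$ the sequence is exact. So $\mathcal S=0$ there, and by (7.6) the mass of $\mathcal D$ there is $O(\rho^{1/5})$.

In (5.4), the measure $\mathcal D$ carries the bounded factor $k_0$, and only $\mathcal S$ carries the factor $\lambda$. By (7.5), (7.8) and (7.9), the terms after the first are therefore at most
$$C\lambda e^{-C_0\lambda(t-t_0)}(\mathsf E+C\rho^{1/5}).$$
For a large $C_0$, independent of $\rho$ and $\tau$, (5.4) thus holds with $\omega=C\lambda\rho^{1/5}$.

At $t_0$, exactness together with (7.5) and (7.6) gives $\mathsf E\le C\rho^{1/5}$. Take $\tau\le1/(10C_0)$. Then every slice limit at a time of $\mathcal T\cap[t_0,t_0+\tau]$ satisfies
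$$\mathsf E\le C\lambda\rho^{1/5-C_0\tau}\le C\lambda\rho^{1/10}.$$

Now let $\rho\to0$. The function $u$ and the measure $\mathcal S$ do not depend on $\rho$, so (7.8) gives $\mathcal S(Q)=0$. By (7.9), $\mathcal D(Q')\to0$.

The shifts $\xi$ then have no jumps, vanish near the top of $Q$, and satisfy $\int h^2|\nabla\xi|^2\to0$. Hence $\xi\to0$ in measure, which means that $|u|=u^0$ in $Q'$. Since $u$ has no jumps in $Q\cap\{h>0\}$ and equals $u^0>0$ outside $Q'$, we conclude that $u=u^0$.

Finally, $\mathcal D(Q')\to0$ and (7.6) give $\sqrt a\,\partial u^\epsilon\to\partial u^0$ in $L^2(Q')$. This proves Lemma 7.2. ∎

## 8 Conclusions

For the double-well theory (2.1), the limit of vanishing regularizing length yields both parts of dynamic LEFM: the wave equation with traction-free crack faces, and the kinetic relation (1.1). The material may fail anywhere and in any direction. The straight crack is selected because, in the frame of the tip, every symmetric competing crack costs more energy than it releases.

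The relation (1.1) enters the proof at one point. It is exactly the condition under which the flux through the translates of the tip field equals the surface energy $\frac12$ of one crack face, as in (7.5).

The theorem does not cover in-plane loading, data without reflection symmetry, tips at rest, or the peridynamic equation of [22]. Theorem 6.1 uses the ordering of scalar translates, so mode I fracture will need a different way to compare displacements.
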